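\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{condition}[thm]{Condition}
\newtheorem{say}[thm]{}
\newtheorem{ques}[thm]{Question}
\newtheorem{rem}[thm]{Remark}

\newcommand{\OO}{{\mathcal O}}
\newcommand{\KK}{{\mathcal K}}
\newcommand{\GG}{{\mathcal G}}
\newcommand{\EE}{{\mathcal E}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\FF}{{\mathbb F}}
\newcommand{\Af}{{\mathbb A}}
\newcommand{\pH}{{}^p\!H}
\newcommand{\pD}{{}^p\!D}
\newcommand{\spec}{\operatorname{Spec}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Tor}{\operatorname{Tor}}
\newcommand{\len}{\operatorname{length}}
\newcommand{\grade}{\operatorname{grade}}
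\newcommand{\depth}{\operatorname{depth}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\cl}{\operatorname{cl}}

\begin{document}

\title{Numerically trivial cycles on local rings}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

Let $R$ be a Noetherian local ring and $F$ a bounded complex of finite free $R$-modules whose homology has finite length. For a finite $R$-module $N$ set
$$
\chi(F\otimes N):=\textstyle\sum_j(-1)^j\len H_j(F\otimes_RN).
$$
As in \cite{Kur04}, we call $N$ {\it numerically trivial} if this number is $0$ for every such $F$. We would like to know when the dimension of $N$ alone forces this.

Over a regular ring, every module of dimension $<\dim R$ is numerically trivial. Dutta, Hochster and McLaughlin found that this fails for a plane on the 3-dimensional quadric cone \cite{DHM85}. Dao and Kurano predicted that such examples occur only above the middle dimension.

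\begin{conj}[{\cite[Conj.3.2(2)]{DK14}}]\label{dk.conj}
Let $R$ be a local domain of dimension $d\geq 1$ with an isolated singularity. Then every finite $R$-module of dimension $\leq d/2$ is numerically trivial.
\end{conj}

The original formulation is that the Chow groups modulo numerical equivalence $\overline{A_i(R)}_{\QQ}$ vanish for $i\leq d/2$. The Riemann--Roch isomorphism turns one form into the other.

The case $\dim N\leq 1$ is due to Foxby \cite{Fox82}. For cones over smooth projective varieties, the conjecture was derived from Grothendieck's standard conjectures in \cite[Rem.7.12]{Kur04} and \cite[Prop.3.3]{DK14}. We know of no earlier result for general rings that goes beyond $\dim N=1$.

We prove Conjecture \ref{dk.conj} for all excellent rings. Almost all of the work goes into the mixed characteristic case.

\begin{thm}\label{main.thm}
Let $R$ be an excellent local domain of dimension $d\geq 1$. A finite $R$-module $N$ is numerically trivial if either
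\begin{enumerate}
\item $\dim N<d/2$, or
\item $\dim N=d/2$ and $R$ has an isolated singularity or contains a field.
\end{enumerate}
\end{thm}

\begin{rem}
The bound cannot be raised to $(d+1)/2$, as shown by the odd dimensional quadric cones \cite{DHM85, RS03}. By \cite[Cor.1.3]{DK14}, the ring $\ZZ_p[[x,y,u]]/(xy-pu)$ gives a similar example in mixed characteristic.

Part (1) allows arbitrary singularities. Our method does not decide what happens for $\dim N=d/2$ on a non-isolated singularity of mixed characteristic. This case lies outside Conjecture \ref{dk.conj}; see Question \ref{middle.ques}.
\end{rem}

A consequence is the following vanishing theorem for intersection multiplicities, which has no hypothesis on the ring.

\begin{cor}\label{grade.cor}
Let $R$ be a Noetherian local ring and $M,N$ finite $R$-modules. Assume that $M$ has finite projective dimension, $M\otimes N$ has finite length and $2\dim N<\grade M$. Then
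$$
\textstyle\sum_j(-1)^j\len\Tor_j^R(M,N)=0.
$$
\end{cor}

Theorem \ref{main.thm} is deduced from a result about $\ell$-adic cohomology with supports, in the following setting.

\begin{condition}\label{main.cond}
$K$ is a finite extension of $\QQ_p$ with residue field $k$ and $S=\spec\OO_K$. The scheme $X$ is integral, affine and of finite type over $S$, with generic fiber $X_\eta$ and special fiber $X_0$. Finally $x\in X_0$ is a closed point and $d:=\dim\OO_{x,X}\geq 1$. We allow $X_\eta=\emptyset$, in which case $X$ is a variety over $k$.
\end{condition}

Fix a prime $\ell\neq p$ and set $\Lambda:=\overline{\QQ}_\ell$. A bar denotes base change to the strict Henselization $\bar S$ of $S$.

\begin{thm}\label{kill.thm}
Assume Condition \ref{main.cond}. Let $Y$ be regular and integral and let $\pi:Y\to X$ be projective, surjective and generically finite. Then
$$
\pi^*:H^m_{\bar x}(\bar X,\Lambda)\to H^m_{\pi^{-1}(\bar x)}(\bar Y,\Lambda)
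$$
is the zero map for $m<d$. If $X_\eta$ is smooth or empty, it is also zero for $m=d$.
\end{thm}

Over a field this is a quick consequence of the decomposition theorem \cite{BBD82}, and it is closely related to the lifting of algebraic cycles to intersection homology \cite{BBFGK95, Web99}. Over $S$ the decomposition theorem is not known, the obstacle being the weight-monodromy conjecture. We show that no form of that conjecture is needed for $m<d$. For $m=d$ we need its local version, which we prove.

\begin{thm}\label{lwm.thm}
Let $X$ be flat and of finite type over $S$, with $X_\eta$ smooth of pure dimension $n$. Then the perverse sheaf of nearby cycles $\Psi_X:=R\Psi_X\Lambda[n]$ is monodromy-pure of weight $n$.
\end{thm}

This is the form for schemes of \cite[Conj.1.4.2]{HZ23}; the terminology is recalled in Definition \ref{mp.defn}. Using the perfectoid methods of \cite{Sch12}, Hansen and Zavyalov settled the case when, locally on the formal model, the generic fiber is \'etale over a polydisc. We reduce to their theorem.

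\section{Outline of the proofs}

There are 4 steps.
\begin{itemize}
\item Section \ref{nearby.sec} proves Theorem \ref{lwm.thm}. We give two operations on smooth affine varieties that retain $\Psi_X$ as a direct summand, and we combine them to make the tangent bundle stably trivial.
\item Section \ref{alt.sec} proves Theorem \ref{kill.thm}. In place of the intersection complex of $X$, whose weights are not known, we use a complex that has the right weights by construction. Its local cohomology still vanishes in low degrees.
\item Section \ref{chern.sec} applies Theorem \ref{kill.thm} to the local Chern characters of $F$. This gives Theorem \ref{main.thm} for the local rings of Condition \ref{main.cond}.
\item Section \ref{red.sec} reduces the general case to these rings. Some care is needed to keep the generic fiber smooth.
\end{itemize}

\begin{say}[Theorem \ref{main.thm} implies Corollary \ref{grade.cor}]
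We may assume that $R$ is complete, $M\neq 0$ and $N=R/\mathfrak q$ for a prime $\mathfrak q$. Let $\mathfrak p\subset\mathfrak q$ be a minimal prime and set $w:=\dim M/\mathfrak pM$. If $\mathfrak r$ is in the support of $M/\mathfrak pM$ then
$$
\grade M\leq\depth R_{\mathfrak r}\leq\dim (R/\mathfrak p)_{\mathfrak r}.
$$
Hence $\dim R/\mathfrak p\geq w+\grade M$. Choose a system of parameters $z_1,\dots,z_w\in\mathfrak q$ for $M/\mathfrak pM$ and a prime $\mathfrak p'\subset\mathfrak q$ that is minimal over $\mathfrak p+(z_1,\dots,z_w)$. Then $\dim R/\mathfrak p'\geq\grade M>2\dim N$. If $F$ is a finite free resolution of $M$, then $F\otimes R/\mathfrak p'$ has finite length homology. Now apply (\ref{main.thm}.1) to $R/\mathfrak p'$.\qed
\end{say}

\section{Weights of nearby cycles}\label{nearby.sec}

In this section all smooth $K$-varieties are pure dimensional, but they may be disconnected. Let $\varpi\in\OO_K$ be a uniformizer.

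\begin{defn}\label{mp.defn}
For $X$ as in Theorem \ref{lwm.thm}, $\Psi_X$ is a perverse sheaf on $\bar X_0$ with an action of the Galois group of $K$. It carries a nilpotent monodromy operator, hence a monodromy filtration $\operatorname{Fil}_\bullet$, centered at $0$. It is {\it monodromy-pure of weight $n$} if $\operatorname{Fil}_a/\operatorname{Fil}_{a-1}$ is pure of weight $n+a$ for every $a$. See \cite{Ill94, HZ23} for the foundations.

This property is Zariski local and passes to direct summands. It can be checked after a smooth, surjective pull-back and it is preserved by finite push-forward.

A smooth, affine $K$-variety $M$ is called {\it good} if Theorem \ref{lwm.thm} holds for every affine $X$ with $X_\eta\cong M$. We have to show that every $M$ is good.
\end{defn}

We use the following result, together with the comparison between algebraic and formal nearby cycles \cite[3.5.13]{Hub96}.

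\begin{thm}[{\cite[Thm.1.4.3]{HZ23}}]\label{hz.thm}
Let $\mathfrak X$ be an admissible formal $\OO_K$-scheme whose rigid generic fiber has an \'etale morphism to the closed unit polydisc of dimension $n$. Then $R\Psi_{\mathfrak X}\Lambda[n]$ is monodromy-pure of weight $n$.\qed
\end{thm}

\begin{lem}\label{stab.lem}
If the tangent bundle $T_M$ is stably trivial then $M$ is good.
\end{lem}

Proof. Choose a closed embedding $M\subset\Af^{n+c}_K$. Its normal bundle is stably trivial, so it is trivial after increasing $c$. Since $M$ is affine, a basis of the normal bundle lifts to $v_1,\dots,v_c\in\OO(M)^{n+c}$. The differential of
$$
f:M\times\Af^c\to\Af^{n+c},\qquad (u,t)\mapsto u+\textstyle\sum t_jv_j(u)
$$
is an isomorphism along $t=0$. Use this isomorphism to trivialize $T_M\oplus\OO_M^c$. The Jacobian determinant of $f$ is then a polynomial $J\in\OO(M)[t]$ with constant term $1$.

Let $X$ be an affine model of $M$. After multiplying the $v_j$ by a high power of $\varpi$ we have $J\in 1+\varpi\OO(X)[t]$. Thus $f$ is \'etale on the rigid generic fiber of the $\varpi$-adic completion of $X\times\Af^c$, and $\varpi^af$ maps it into the unit polydisc for $a\gg 1$. By Theorem \ref{hz.thm}, $\Psi_{X\times\Af^c}$ is monodromy-pure of weight $n+c$. Hence $\Psi_X$ is monodromy-pure of weight $n$.\qed

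\begin{lem}\label{finite.lem}
Let $M'\to M$ be a finite, flat surjection of smooth, affine varieties. If $M'$ is good then so is $M$.
\end{lem}

Proof. Let $g:X'\to X$ be the normalization of $X$ in $M'$. It is finite, and the trace map shows that $\Psi_X$ is a direct summand of $g_*\Psi_{X'}$.\qed

\begin{defn}\label{proj.defn}
Let $E$ be a vector bundle of rank $e+1$ on $M$. Let $\Pi(E)$ be the closed subvariety of the total space of $\End(E)$ that consists of the idempotents of rank $1$. It is affine, and smooth over $M$ of relative dimension $2e$. On $\Pi(E)$ the pull-back of $E$ splits as $L\oplus Q$, where $L$ is a line bundle, and
$$
T_{\Pi(E)/M}\cong (L^*\otimes Q)\oplus(Q^*\otimes L).
\eqno{(\ref{proj.defn}.1)}
$$
\end{defn}

The next lemma is the main point of this section. Like the transfer of \cite{BG75}, it rests on the nonvanishing of the Euler characteristic of the fiber.

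\begin{lem}\label{proj.lem}
If $\Pi(E)$ is good then so is $M$.
\end{lem}

Proof. Let $X$ be an affine model of $M$. We construct two models of $\Pi(E)$.

Write $E$ as a quotient of a trivial bundle and take the closure of the graph of the resulting map to a Grassmannian. We get a projective morphism $\beta:X'\to X$, which is an isomorphism over $M$, such that $E$ extends to a vector bundle $\EE$ on $X'$. Let $P\to X'$ be the bundle of lines $L\subset\EE$. Let $V\to P$ parametrize the maps $\phi:\EE\to L$ such that $\phi|_L$ is multiplication by $\varpi$. It is a torsor under $(\EE/L)^*\otimes L=\Omega_{P/X'}$, so $V$ is smooth over $X'$. The map $\phi\mapsto\phi/\varpi$ identifies $V_\eta$ with $\Pi(E)$, while $V_0$ is the total space of $\Omega_{P_0/X'_0}$.

Next choose generators $u_1,\dots,u_b$ of the $K$-algebra $\OO(\Pi(E))$. Multiplying by a power of $\varpi$, we may assume that they lie in $\varpi\OO(V)$. Set
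$$
W:=\spec\OO(X)[u_1,\dots,u_b]\subset X\times\Af^b.
$$
Then $W$ is an affine model of $\Pi(E)$. The morphism $V\to W$ is an isomorphism on the generic fibers and it sends $V_0$ into the zero section $z:X_0\to X_0\times\Af^b$. We regard $\Psi_W$ as a sheaf on $X_0\times\Af^b$ and claim that
$$
z_*\Psi_X(-e)\quad\mbox{is a direct summand of}\quad\Psi_W.
\eqno{(\ref{proj.lem}.1)}
$$
Since $\Psi_W$ is monodromy-pure of weight $n+2e$, this proves the lemma.

Extend $V\to W$ to a proper morphism $h:V^c\to W$ such that $V$ is open and schematically dense in $V^c$. Then $V^c_\eta=V_\eta$. Set $\GG:=R\Psi_{X'}\Lambda$ and ${\mathcal H}:=R\Psi_{V^c}\Lambda$. Nearby cycles commute with proper push-forward and with smooth pull-back. Thus $R\beta_*\GG=R\Psi_X\Lambda$, $Rh_*{\mathcal H}=R\Psi_W\Lambda$ and ${\mathcal H}|_{V_0}$ is the pull-back of $\GG$.

Let $\rho:P_0\to X'_0$ be the projection and $\sigma:P_0\to V_0\subset V^c_0$ the zero section. Since $P_0$ is proper over $X_0$, it is closed in $V_0^c$. By relative purity for the smooth pair $(V_0,P_0)$ over $X'_0$, the adjunction maps $\sigma_*\sigma^!{\mathcal H}\to{\mathcal H}\to\sigma_*\sigma^*{\mathcal H}$ take the form
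$$
\sigma_*\rho^*\GG(-e)[-2e]\to{\mathcal H}\to\sigma_*\rho^*\GG.
$$
Their composite is the cup product with the top Chern class of the normal bundle $\Omega_{P_0/X'_0}$. Apply $Rh_*$ and note that $h\sigma=z\beta\rho$. Compose on the left end with the map induced by the unit $\GG\to R\rho_*\rho^*\GG$, and on the right end with the one induced by the trace $R\rho_*\rho^*\GG\to\GG(-e)[-2e]$. We get
$$
z_*R\Psi_X\Lambda(-e)[-2e]\to R\Psi_W\Lambda\to z_*R\Psi_X\Lambda(-e)[-2e].
$$
The composite is multiplication by $\deg c_e(\Omega_{{\mathbb P}^e})=(-1)^e(e+1)\neq 0$. All the morphisms of special fibers that we used are defined over $k$, so these maps are Galois equivariant. Shifting by $n+2e$ gives (\ref{proj.lem}.1).\qed

\begin{lem}\label{monoid.lem}
Fix $r\geq 1$ and let $G$ be the ideal generated by $t-1$ in $\ZZ[t,t^{-1}]/(t-1)^r$. Let $\Sigma\subset G$ be the additive monoid generated by the elements
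$$
t^a+t^{-a}-2\quad\mbox{and}\quad t^a-t^{am}\qquad\mbox{for $a\in\ZZ$, $m\geq 1$.}
$$
Then $1-t\in\Sigma$.
\end{lem}

Proof. The group $G$ is free of finite rank and it is generated by the $t^a-1$. Let $\lambda:G\to{\mathbb R}$ be additive and nonnegative on $\Sigma$. By the binomial formula, $f(a):=\lambda(t^a-1)$ is a polynomial in $a$. For $m\geq 1$ it satisfies
$$
f(m)\leq f(1),\qquad f(-m)\leq f(-1)\quad\mbox{and}\quad f(m)+f(-m)\geq 0.
$$
So $f$ is bounded on $\ZZ$, hence constant. As $f(0)=0$, we get $\lambda=0$. Therefore the convex cone spanned by $\Sigma$ is all of $G\otimes{\mathbb R}$.

If $g\in\Sigma$, it follows that $-cg\in\Sigma$ for some integer $c\geq 1$, and then $-g=-cg+(c-1)g\in\Sigma$. Thus $\Sigma$ is a group. Finally
$$
\textstyle\sum_{m=0}^r(-1)^m\binom rm(t^m-t)=(1-t)^r=0.
$$
The terms with $m\geq 1$ lie in $\Sigma$, hence so does the term with $m=0$.\qed

\begin{say}[Proof of Theorem \ref{lwm.thm}]
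Replace $M$ by $\Pi(T_M)$, then by $\Pi(Q)$ and so on, until the pull-back of the original tangent bundle is a direct sum of line bundles. By Lemma \ref{proj.lem} and (\ref{proj.defn}.1), we are reduced to the case when the class $\tau_M:=[T_M]-\dim M\in K_0(M)$ has the form
$$
\tau_M=\textstyle\sum_j\bigl([L_j]-1\bigr)\quad\mbox{for some line bundles $L_j$.}
$$
For a line bundle $L$ and $a\in\ZZ$ there are two ways to form a new variety $M'\to M$.
\begin{enumerate}
\item Take $M'=\Pi(L^a\oplus\OO_M)$. By (\ref{proj.defn}.1) the class of $T_{M'/M}$ is $[\End(L^a\oplus\OO_M)]-2$. Thus $\tau_{M'}$ is the pull-back of $\tau_M+[L^a]+[L^{-a}]-2$.
\item Fix $m\geq 1$. Since $L^{am}$ is globally generated and $K$ has characteristic $0$, it has a section $s$ that is transversal to the zero section. Let $M'$ be given by the equation $v^m=s$ in the total space of $L^a$. It is smooth, and it is finite and flat over $M$. Here $\tau_{M'}$ is the pull-back of $\tau_M+[L^a]-[L^{am}]$.
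\end{enumerate}
In both cases $M$ is good if $M'$ is, by Lemmas \ref{proj.lem} and \ref{finite.lem}.

Each $[L_j]-1$ is nilpotent in $K_0(M)$. By Lemma \ref{monoid.lem}, a finite sequence of these operations, applied to the pull-backs of $L_j$, adds $1-[L_j]$ to $\tau_M$. Doing this for every $j$ gives a smooth, affine variety with $\tau=0$. Its tangent bundle is stably trivial, so it is good by Lemma \ref{stab.lem}.\qed
\end{say}

\section{Pull-back to an alteration}\label{alt.sec}

\begin{say}[Mixed complexes]\label{mixed.say}
We use the following facts about mixed complexes on a scheme of finite type over $k$; see \cite[5.1.14, 5.1.15, 5.3.5]{BBD82}. Direct images preserve lower bounds on weights, and a mixed perverse sheaf has a weight filtration $W_\bullet$. If $C_1$ has weights $\leq 0$ and $C_2$ has weights $\geq 1$ then
\begin{enumerate}
\item every morphism $C_1\to C_2$ becomes zero over $\bar k$ and
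\item $\Hom(C_1,C_2[1])=0$.
\end{enumerate}
\end{say}

The triangle in the next lemma is a weight decomposition in the sense of \cite{Bon10}. Extensions across a closed subset that are defined by weights, rather than by perversity, are studied for motives in \cite{Wil17}. What matters for us is that the truncation creates no new perverse degrees.

\begin{lem}\label{trunc.lem}
Every bounded mixed complex $C$ sits in a distinguished triangle $C'\to C\to C''\to$ such that $C'$ has weights $\leq 0$ and $C''$ is an iterated extension of the complexes $\bigl(\pH^m(C)/W_m\bigr)[-m]$. In particular $C''$ has weights $\geq 1$.
\end{lem}

Proof. If $C$ has only one nonzero perverse cohomology sheaf, use its weight filtration. Otherwise a perverse truncation writes $C$ as the cone of a map $C_2[-1]\to C_1$, where the lemma holds for $C_1$ and $C_2$ by induction. The composite $C_2'[-1]\to C_1''$ is zero by (\ref{mixed.say}.2). So $C'_2[-1]\to C_1$ lifts to $C'_1$. By the $3\times 3$ lemma \cite[1.1.11]{BBD82} we get a triangle $C'\to C\to C''\to$, where $C'$ is an extension of $C'_2$ by $C'_1$ and $C''$ is an extension of $C''_2$ by $C''_1$.\qed

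\begin{say}[Proof of Theorem \ref{kill.thm} when $X_\eta=\emptyset$]
This argument is modeled on \cite{Web99}. Let $Y'$ be a connected component of $\bar Y$. By the decomposition theorem \cite[5.3.8, 5.4.5]{BBD82}, $R\pi_*\Lambda_{Y'}$ is a direct sum of shifts of simple perverse sheaves. The space $\Hom(\Lambda_{\bar X},R\pi_*\Lambda_{Y'})=H^0(Y',\Lambda)$ is 1-dimensional, so the unit map factors through a single summand. The unit is nonzero at the generic point of $\pi(Y')$. Thus this summand is ${\mathcal P}[-d]$, where ${\mathcal P}$ is simple with $d$-dimensional support. Since $d\geq 1$, we have $H^m_{\bar x}(\bar X,{\mathcal P}[-d])=0$ for $m\leq d$.\qed
\end{say}

\begin{say}[Proof of Theorem \ref{kill.thm} when $X_\eta\neq\emptyset$]\label{kill.pf}
Let $j:X_\eta\to X$ and $\iota:X_0\to X$ be the inclusions. Set $n:=\dim X_\eta=d-1$ and $\KK:=R\pi_*\Lambda_Y$.

\medskip
{\it Step 1} (The generic fiber).
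We find a direct summand $M$ of $j^*\KK$ such that $M[n]$ is perverse on $X_\eta$ and the unit map factors as $\Lambda\to M\to j^*\KK$.

If $X_\eta$ is smooth we take $M:=\Lambda$, which is split off by the Gysin map. In general, since $Y_\eta$ is smooth, the relative hard Lefschetz theorem \cite[6.2.10]{BBD82} holds for $j^*\KK$; it can be checked over the algebraic closure of $K$. By Deligne's criterion \cite{Del94} we get, already over $K$, that
$$
j^*\KK\cong\textstyle\bigoplus_m\pH^m(j^*\KK)[-m].
$$
Again $\Hom(\Lambda,j^*\KK)=H^0(Y_\eta,\Lambda)$ is 1-dimensional, so the unit factors through one summand $M$. Looking at the generic point of $X_\eta$ shows that it is the one with $m=n$.

\medskip
{\it Step 2} (The special fiber).
Stratify $Y_0$ by smooth, connected subvarieties $i_T:T\to Y$. By absolute purity \cite{Rio14}, $i_T^!\Lambda_Y=\Lambda_T(-c)[-2c]$, where $c$ is the codimension of $T$ in $Y$. This is pure of weight $0$. The complex $\iota^!\KK$ is an iterated extension of the direct images of these, so
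$$
\iota^!\KK\quad\mbox{is mixed of weights $\geq 0$.}
\eqno{(\ref{kill.pf}.1)}
$$
Also $\iota^*\KK$ is mixed by proper base change. Hence the cone $\iota^*Rj_*j^*\KK$ of $\iota^!\KK\to\iota^*\KK$ is mixed, and so is its direct summand
$$
C:=\iota^*Rj_*M.
$$
Over $\bar k$, the complex $C$ is the cohomology of the inertia group $I$ with values in $R\Psi M$, and $R\Psi M[n]$ is perverse \cite[Sec.4]{Ill94}. Thus
$$
C\in\pD^{\geq n}\quad\mbox{and}\quad\pH^n(C)=\bigl(R\Psi M[n]\bigr)^I.
$$
Choose $C'\to C\to C''\to$ as in Lemma \ref{trunc.lem}. Then $C''\in\pD^{\geq n}$.

Assume that $X_\eta$ is smooth. Then $\pH^n(C)=\Psi_X^I$ lies in the kernel of the monodromy operator, hence in $\operatorname{Fil}_0\Psi_X$. By Theorem \ref{lwm.thm} it has weights $\leq n$. So in this case $C''\in\pD^{\geq n+1}$.

\medskip
{\it Step 3} (Gluing).
Define a complex $P$ on $X$ by the distinguished triangle
$$
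P\to Rj_*M\to\iota_*C''\to.
$$
Then $j^*P=M$, $\iota^*P\cong C'$ and $\iota^!P\cong C''[-1]$. Therefore $H^m_{\bar x}(\bar X,P)=H^{m-1}_{\bar x}(\bar X_0,C'')$. By Step 2,
$$
H^m_{\bar x}(\bar X,P)=0\quad\mbox{for $m<d$, and also for $m=d$ if $X_\eta$ is smooth.}
\eqno{(\ref{kill.pf}.2)}
$$

\medskip
{\it Step 4} (Factoring the pull-back).
The composite $\Lambda_X\to Rj_*M\to\iota_*C''$ is adjoint to a map $\Lambda_{X_0}\to C''$. It vanishes over $\bar S$ by (\ref{mixed.say}.1). Thus, on $\bar X$, the map $\Lambda\to Rj_*M$ lifts to $a:\Lambda\to P$.

Similarly, the composite
$$
P\to Rj_*M\to Rj_*j^*\KK\to\iota_*\iota^!\KK[1]
$$
is adjoint to a map $C'\to\iota^!\KK[1]$. It vanishes over $\bar S$ by (\ref{kill.pf}.1) and (\ref{mixed.say}.1). Thus, on $\bar X$, the map $P\to Rj_*j^*\KK$ lifts to $b:P\to\KK$.

Now $ba$ is an element of $H^0(\bar Y,\Lambda)$ that equals $1$ on the generic fiber, which is dense in $\bar Y$. So $ba$ is the unit map, and $\pi^*$ factors through $H^m_{\bar x}(\bar X,P)$. We conclude by (\ref{kill.pf}.2).\qed
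\end{say}

\section{Local Chern characters}\label{chern.sec}

\begin{say}[Two versions of the Chern character]\label{ch.say}
Let $T$ be an integral, quasi-projective $S$-scheme, $E\subsetneq T$ a closed subset and $F$ a bounded complex of vector bundles on $T$ that is exact outside $E$.

There is a localized Chern character $\ch_i(F)$ that takes cycles on $T$ to rational cycle classes on $E$, lowering the dimension by $i$. It commutes with proper push-forward and with Chern classes, and it is additive in $F$; see \cite[Secs.18.1, 20.1]{Ful98} or \cite{Rob98}. There is also a class
$$
\ch_i^\ell(F)\in H^{2i}_{\bar E}\bigl(\bar T,\Lambda(i)\bigr)
$$
that commutes with pull-back \cite{Ive76}.

We compare them only in the following situation. Call $F$ {\it split} if it is filtered by subcomplexes whose successive quotients have the form $L_a(-D_a)\hookrightarrow L_a$, where $L_a$ is a line bundle in some degree $n_a$ and $D_a$ is an effective Cartier divisor supported in $E$. For $i\geq 1$ set
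$$
q_i(u,v):=\frac{u^i-(u-v)^i}{i!\,v}\quad\mbox{and}\quad
\gamma_a:=(-1)^{n_a}q_i\bigl(c_1(L_a),c_1(\OO_T(D_a))\bigr).
$$
For split $F$ we have
$$
\ch_i(F)\cap[T]=\textstyle\sum_a\gamma_a\cap[D_a]
\quad\mbox{and}\quad
\ch^\ell_i(F)=\textstyle\sum_a\gamma_a\cup\cl(D_a).
\eqno{(\ref{ch.say}.1)}
$$

Since \cite{Ive76} is written for topological spaces, we recall how to get the $\ell$-adic statements. Consider the stack over $\bar S$ of complexes of vector bundles with the same ranks as $F$. The exact complexes form an open substack. It is the classifying stack of an extension of a product of general linear groups by a split unipotent group, so it has no cohomology in odd degrees. The alternating sum of the $i$th Chern characters of the terms vanishes on this substack. It therefore lifts uniquely to cohomology with supports in the complement, and $\ch_i^\ell(F)$ is the pull-back of this lift.

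Next consider the stack of filtered complexes whose quotients are 2-term complexes of line bundles. The open substack where all the quotients are exact is again such a classifying stack. So there the second formula of (\ref{ch.say}.1) can be checked after forgetting the supports, where it is the additivity of the usual Chern character.
\end{say}

\begin{prop}\label{ft.prop}
Assume Condition \ref{main.cond}. Let $F$ be a bounded complex of finite free $\OO_X$-modules that is exact outside $x$, and let $N$ be a coherent sheaf. Assume that $2\dim N_x<d$, or that $2\dim N_x=d$ and $X_\eta$ is smooth or empty. Then $\chi(F\otimes N)=0$.
\end{prop}

Proof. By the local Riemann--Roch formula \cite[Exmp.18.3.12, Sec.20.1]{Ful98}, $\chi(F\otimes N)$ is a $\QQ$-linear combination of numbers $\deg\bigl(\ch_i(F)\cap[Z]\bigr)$, where $Z\ni x$ is an integral, closed subscheme and $i=\dim\OO_{x,Z}\leq\dim N_x$. We show that each of these is $0$. For $i=0$ we get a multiple of the alternating sum of the ranks of $F$, which is $0$ since $d\geq 1$. Assume that $i\geq 1$.

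First we split $F$. Over $Z\setminus\{x\}$ the kernels of the differentials are subbundles $K_j\subset F_j$, and $F_j/K_j\cong K_{j-1}$. Let $T^\circ$ be the fiber product of the complete flag bundles of the $K_j$. On $T^\circ$ each $F_j$ acquires a complete flag. Let $T$ be the closure of $T^\circ$ in the fiber product of the flag bundles of the $F_j|_Z$. The flags extend to $T$, and they show that the pull-back of $F$ to $T$ is split.

By \cite[4.1, 6.5]{dJ96} there is a $\pi:Y\to X$ as in Theorem \ref{kill.thm}. Replace $T$ by a component of $T\times_XY$ that dominates it, and then by a regular, projective alteration. We now have a projective surjection $g:T\to Z$ such that $T$ is regular and integral, $g^*F$ is split and $T\to X$ factors through $Y$. Set $E:=g^{-1}(x)$. By Theorem \ref{kill.thm},
$$
\ch_i^\ell(g^*F)=g^*\ch_i^\ell(F)=0\quad\mbox{in}\quad H^{2i}_{\bar E}\bigl(\bar T,\Lambda(i)\bigr).
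\eqno{(\ref{ft.prop}.1)}
$$

Let $r$ be the dimension of the generic fiber of $g$ and set $m:=i+r$. Since $T$ and $S$ are regular, $T\to S$ is a local complete intersection morphism, of virtual relative dimension $m-1$. As $E$ is proper over $k$, there is a Gysin map
$$
{\textstyle\int}:H^{2m}_{\bar E}\bigl(\bar T,\Lambda(m)\bigr)\to H^2_{\bar S_0}\bigl(\bar S,\Lambda(1)\bigr)=\Lambda.
$$
Gysin maps are compatible with composition, and for flat morphisms they are given by the trace \cite[Sec.2.5]{Rio14}. For a prime divisor $D\subset E$, compare the two factorizations $D\to T\to S$ and $D\to\spec k\to S$. We get that
$$
{\textstyle\int}\gamma\cup\cl(D)=\deg\bigl(\gamma\cap[D]\bigr)
$$
for every homogeneous polynomial $\gamma$ of degree $m-1$ in first Chern classes. By linearity this holds for every divisor supported in $E$.

Let $H$ be ample on $T$ and let $e>0$ be its degree on the generic fiber of $g$. Then $g_*\bigl(c_1(H)^r\cap[T]\bigr)=e[Z]$. Using (\ref{ch.say}.1) we obtain
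$$
e\deg\bigl(\ch_i(F)\cap[Z]\bigr)
=\textstyle\sum_a\deg\bigl(c_1(H)^r\gamma_a\cap[D_a]\bigr)
={\textstyle\int}c_1(H)^r\cup\ch_i^\ell(g^*F).
$$
This is $0$ by (\ref{ft.prop}.1).\qed

\section{Reduction to finite residue fields}\label{red.sec}

The method of describing a complex by equations, and then solving these over a smaller ring, goes back to \cite{PS73}. We use it in the form provided by Popescu's theorem.

\begin{say}[Set-up]\label{setup.say}
Let $R,F,N$ be as in Theorem \ref{main.thm}. The completion $\hat R$ is reduced and equidimensional. If $R$ has an isolated singularity, then so does every irreducible component of $\spec\hat R$. The completion of $N$ has a filtration whose quotients are modules over these components. We may thus assume that $R$ is a complete domain.

By Cohen's theorem $R$ is finite over a regular subring $A$ with the same residue field $\kappa$. There are three cases, and in each we fix a further subring $A_0\subset A$.
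\begin{enumerate}
\item $A=\kappa[[x_1,\dots,x_d]]$ has characteristic $p$ and $A_0:=\FF_p[x_1,\dots,x_d]$.
\item $A=\kappa[[x_1,\dots,x_d]]$ has characteristic $0$ and $A_0:=\ZZ[x_1,\dots,x_d]$.
\item $A=V[[x_2,\dots,x_d]]$ for a Cohen ring $V$ and $A_0:=\ZZ[x_2,\dots,x_d]$. Here we set $x_1:=p$.
\end{enumerate}
Write $\mathbf x=(x_1,\dots,x_d)$. Since prime fields are perfect and $A_0$ is excellent, $A_0\to A$ is a regular homomorphism. By \cite{Pop86}, $A$ is a filtered colimit of smooth $A_0$-algebras $B$. To {\it enlarge} $B$ means to pass to a later term of this system.

A {\it test ring} is a regular, local $A_0$-algebra in which $x_1,\dots,x_d$ is a regular system of parameters. For example, $A$ is one. A test ring is {\it standard} if, for some finite field $k$, it is the Henselization at $\mathbf x$ of $k[x_1,\dots,x_d]$ in cases (1--2), or of $W(k)[x_2,\dots,x_d]$ in case (3). Every $B$ as above maps to a standard test ring. Indeed, $B/\mathbf xB$ is nonzero and of finite type over $\ZZ$, so it has a point over a finite field, and this point lifts by smoothness.
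\end{say}

\begin{lem}\label{spread.lem}
There are a smooth $A_0$-algebra $B\to A$, a finite $B$-algebra $R_B$, a finite $R_B$-module $N_B$ and a bounded complex $F_B$ of finite free $R_B$-modules that give $R,N,F$ by base change to $A$, and that have the following property. If $B\to A'$ is any $A_0$-homomorphism to a test ring and $R',N',F'$ are obtained by base change, then
\begin{enumerate}
\item $R'$ is torsion free over $A'$ and $\Tor^B_j(R_B,A')=0$ for $j>0$,
\item $F'$ has finite length homology and $\dim N'\leq\dim N$,
\item $\chi(F'\otimes_{R'}N')=\chi(F\otimes_RN)$, where on the left we use lengths over $A'$.
\end{enumerate}
\end{lem}

Proof. The objects $R,N,F$ are finitely presented, so they descend to some $B$. We may also assume that a power of each $x_j$ is null-homotopic on $F_B$. Then $F'$ has finite length homology.

Let $J\subset B$ be an ideal such that $JA$ has grade $\geq h$, where $h\leq d$. Choose a system of parameters $z_1,\dots,z_d$ of $A$ with $z_1,\dots,z_h\in JA$. After enlarging $B$, the $z_j$ and the relations
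$$
z_1,\dots,z_h\in J\quad\mbox{and}\quad\mathbf x^c\subset(z_1,\dots,z_d)\subset\mathbf x
$$
all come from $B$, for some $c$. Then $J$ generates an ideal of grade $\geq h$ in every test ring over $B$. The same holds in $B_{\mathfrak b}$ for every prime $\mathfrak b\supset\mathbf x$, since $x_1,\dots,x_d$ is a regular sequence there.

We apply this first to generators of the annihilator of $N$ in $A$, which we may assume to lie in $B$ and to kill $N_B$. This gives (2).

Next, a finite free complex is acyclic iff, for every $j$, the minors of the expected size of its $j$th differential generate an ideal of grade $\geq j$ \cite[Sec.1.4]{BH93}. So an acyclic complex of finite free $A$-modules of length $\leq d$ descends to a complex over $B$ that is acyclic over every $A'$ and every $B_{\mathfrak b}$ as above. Use this for a minimal resolution of $N$ over $A$, and for a minimal resolution of $R$ followed by an embedding $R\subset A^m$. Enlarging $B$, we may assume that the descended resolutions present $N_B$ and $R_B$. Since $B\to A'$ factors through some $B_{\mathfrak b}$, we get (1) and also that $\Tor^B_j(N_B,A')=0$ for $j>0$.

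Inverting an element of $B$ that is a unit in $A$, we may assume that the regular ring $B_0:=B/\mathbf xB$ is a domain. The homology of $G:=F_B\otimes_{R_B}N_B$ is killed by a power of $\mathbf x$. By d\'evissage its alternating sum defines a class in $G_0(B_0)=K_0(B_0)$; let $\rho$ be the rank of this class. The function
$$
H\mapsto\textstyle\sum_j(-1)^j\len_{A'}\Tor^B_j(H,A')
$$
is additive on finite $B$-modules killed by a power of $\mathbf x$. On a projective $B_0$-module it equals the rank, as the Koszul complex shows. The terms of $G$ are sums of copies of $N_B$, so $G\otimes^L_BA'=F'\otimes_{R'}N'$. Hence $\chi(F'\otimes_{R'}N')=\rho$ for every $A'$, including $A'=A$. This proves (3).\qed

\begin{lem}\label{isol.lem}
In case (\ref{setup.say}.3), assume that $R$ has an isolated singularity. Then there is a map $B\to A'$ to a standard test ring such that $R'[1/p]$ is regular.
\end{lem}

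Proof. Localizing $B$, we may assume that it is \'etale over a polynomial ring $A_0[y_1,\dots,y_s]$. Let $J\subset B$ be the ideal of the image of the non-regular locus of $\spec R_B$.

Since $B$ is regular, $A$ has finite flat dimension over it. By (\ref{spread.lem}.1), $R$ then has finite flat dimension over $R_B$. Regularity descends along local homomorphisms of finite flat dimension \cite[Thm.R]{Apa99}. So $R_B$ is regular at the image of every non-maximal prime of $R$. Since $R=R_B\otimes_BA$, it follows that no non-maximal prime of $A$ contains $JA$. That is, $\mathbf x^cA\subset JA$ for some $c$. This inclusion already holds in some later term of the system, and that term maps to a standard test ring. We get
$$
\phi:B\to A'\quad\mbox{such that}\quad\mathbf x^cA'\subset\phi(J)A'.
$$

We now move $\phi$ into general position. Let $C$ be the Henselization of $A'[t_1,\dots,t_s]$ at $(\mathbf x,\mathbf t)$. Since $B$ is \'etale over $A_0[y]$, the assignment $y_j\mapsto\phi(y_j)+p^ct_j$ lifts to a homomorphism $\Phi:B\to C$ that agrees with $\phi$ modulo $p^c\mathbf t$. Thus
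$$
\mathbf x^cC\subset\Phi(J)C+\mathbf t\cdot\mathbf x^cC.
$$
By Nakayama's lemma $\mathbf x^cC\subset\Phi(J)C$, so $J$ generates the unit ideal of $C[1/p]$. The elements $\Phi(y_j)$ are polynomial coordinates on $A'[1/p][t]$, hence $B\to C[1/p]$ is a regular homomorphism. Therefore $R_B\otimes_BC[1/p]$ is a regular ring.

Set $K:=W(k)[1/p]$. The map $\Phi$ factors through an \'etale neighborhood $C_1$ of the origin of $W(k)[x_2,\dots,x_d,t]$. After shrinking $C_1$, the $K$-algebra $R_B\otimes_BC_1[1/p]$ is smooth. By generic smoothness, its fiber over $t=\tau$ is smooth for all $\tau$ in a dense, open subset of $\Af^s_K$. We can choose such a $\tau$ with coordinates in $pW(k)$. The composite $B\to C\to C/(t-\tau)=A'$ has the required property.\qed

\begin{say}[Proof of Theorem \ref{main.thm}]
Take $B$ as in Lemma \ref{spread.lem} and a map $B\to A'$ to a standard test ring. If $R$ has mixed characteristic and $\dim N=d/2$, choose this map as in Lemma \ref{isol.lem}. It remains to show that $\chi(F'\otimes N')=0$.

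The objects $R',N',F'$ are defined over an affine, \'etale neighborhood of the origin. We get a scheme $X'$ of finite type over $S=\spec W(k)$, and $\chi(F'\otimes N')$ is a sum of contributions from the finitely many points $x\in X'$ over the origin. Fix such an $x$ and shrink $X'$ around it, so that $F'$ is exact outside $x$. If we used Lemma \ref{isol.lem}, we may also assume that $X'_\eta$ is smooth. If $R$ contains a field then $X'_\eta$ is empty.

By (\ref{spread.lem}.1) and the going-down theorem, every irreducible component $X\subset X'$ through $x$ has dimension $d$ at $x$. So it satisfies Condition \ref{main.cond}. Filter $N'$ so that each quotient is a sheaf on one of these components. By (\ref{spread.lem}.2) the quotients have dimension $\leq\dim N$ at $x$, so each contributes $0$ by Proposition \ref{ft.prop}.\qed
\end{say}

\section{Open problems}

\subsection*{Non-isolated singularities}{\ }

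\begin{ques}\label{middle.ques}
Let $R$ be an excellent local domain of mixed characteristic and even dimension $d\geq 2$, with arbitrary singularities. Is every module of dimension $d/2$ numerically trivial?
\end{ques}

Our proof would give a positive answer if the perverse sheaf $\pH^n(C)$ in Step 2 of (\ref{kill.pf}) had weights $\leq n$ for singular $X_\eta$ as well. The method of Section \ref{nearby.sec} depends on the tangent bundle of $X_\eta$ and does not apply to this.

\subsection*{Proofs without weights}{\ }

Corollary \ref{grade.cor} is a statement about lengths of modules, yet our proof goes through the Weil conjectures. It would be interesting to have an argument within commutative algebra, even for $\dim N=2$.

\end{document}
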